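# Hölder continuity of the spatial gradient for the parabolic (1,p)-Laplace equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spatial gradient of a weak solution of $\partial_tu-\Delta_1u-\Delta_pu=f$ is Hölder continuous across facets, in every dimension. Only continuity was known, even in the stationary case. We also show that the exponent cannot exceed $\frac{2}{3(p-1)}$. In particular, solutions of the Bingham equation ($p=2$) need not be $C^{1,1}$.

## 1. Known results and new results

Let $n\ge2$ and $1<p<\infty$, and consider
$$\partial_tu-\Delta_1u-\Delta_pu=f. \tag{1}$$

For stationary solutions, continuity of $\nabla u$ was proved by Fuchs–Seregin [FS] for $n=p=2$, by Giga–Tsubouchi [GT] for convex solutions, and by Tsubouchi [T1] in general. Tsubouchi [T2] proved continuity for (1) when $p>\frac{2n}{n+2}$ and $f\in L^q$, $q>n+2$. He then treated smaller $p$ [T3], and systems with $f\in L^r_tL^q_x$, $\frac nq+\frac2r<1$ [T4].

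These works give Hölder estimates only for the gradient truncated at a level $\delta>0$, and the exponent degenerates as $\delta\to0$. Both [T2] and [T4] state Hölder continuity of $\nabla u$ as an open problem, even for stationary solutions. I know of no later solution. We solve this problem for scalar equations.

We treat the equation
$$\partial_tu-\operatorname{div}X=f,\qquad X=Z+DG(\nabla u),\qquad Z\in\partial\Phi(\nabla u)\ \text{a.e.}, \tag{2}$$
in the sense of distributions, under the following assumptions.

* **(H1)** $\Phi$ is convex and positively one-homogeneous. For $z\ne0$ it is positive and smooth, and $D^2\Phi(z)$ is positive definite on $z^\perp$.
* **(H2)** $G\in C^1(\mathbb R^n)\cap C^\infty(\mathbb R^n\setminus\{0\})$, $G(0)=0$, $D^2G(z)\ge\lambda|z|^{p-2}I$ with $\lambda>0$, and $|D^kG(z)|\le\Lambda_k|z|^{p-k}$ for $k\ge1$.

Equation (1) is the case $\Phi=|z|$, $G=|z|^p/p$. We call $n,p,\Phi,\lambda,(\Lambda_k)$ the *data*, and write $Q_r=B_r\times(-r^2,r^2)$.

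**Theorem A.** Let $0<\beta\le1$. There is $\alpha>0$, depending only on the data and $\beta$, with the following property. Suppose $u$ solves (2) in $Q_2$, $|\nabla u|\le M$, and $\iint_{Q_r(x,t)}|f|\le Kr^{n+1+\beta}$ whenever $Q_r(x,t)\subset Q_2$. Then
$$|\nabla u(x,t)-\nabla u(y,s)|\le C\big(|x-y|+|t-s|^{1/2}\big)^\alpha\quad\text{in }Q_1,$$
where $C$ depends only on the data, $\beta$, $M$ and $K$.

The known continuity theorems supply the local gradient bound, and Hölder's inequality gives the condition on $f$. We obtain the following.

**Corollary B.** We have $\nabla u\in C^{\alpha,\alpha/2}_{\rm loc}$, with $\alpha>0$ independent of $u$, in each of these cases.

1. $u$ is a weak solution of (2) in the sense of [T2], with $p>\frac{2n}{n+2}$ and $f\in L^q$, $q>n+2$.
2. $u$ is a scalar weak solution of (1) in the sense of [T4], with $p>1$ and $f\in L^r_tL^q_x$, $\frac nq+\frac2r<1$. If $p\le\frac{2n}{n+2}$, we assume as in [T4] that $u\in L^s_{\rm loc}$ for some $s>n(2-p)/p$.
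3. $u\in W^{1,p}$ is a stationary solution of (2), with $p>1$ and $f\in L^q$, $q>n$.

The radial solution $(|x|-1)_+^{p'}/p'$ is proposed in [T2, T4] as an indicator of the best possible regularity. Its gradient has Hölder exponent $\min\{1,\frac1{p-1}\}$. For $p>5/3$, other solutions are less regular.

**Theorem C.** For every $n\ge2$ and $p>1$, equation (1) with $f=0$ has a stationary solution in a ball whose gradient is not $C^\alpha_{\rm loc}$ for any $\alpha>\frac2{3(p-1)}$.

Our anisotropic class is narrower than that of [T2], which allows $C^2$ densities and degenerate $\Phi$. We do not determine the optimal exponent.

**Method.** Where $|\nabla u|\approx\mu$, the ellipticity ratio is $\sigma^{-2}$, with $\sigma^2=\mu^{p-1}$. We prove the usual $p$-Laplace alternative (either the gradient drops or the solution is smooth) with constants independent of $\sigma$. A separate argument reduces the parabolic problem to the stationary one.

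Several ideas come from elsewhere. Minimality of level sets goes back to Bombieri–De Giorgi–Giusti, and Moser's method on minimal hypersurfaces to Bombieri–Giusti. Using $u$ as a coordinate is von Mises' transformation. Cardaliaguet–Muñoz–Porretta combined such Lagrangian coordinates with intrinsic scaling for one-dimensional mean field games. Our penalization is in the spirit of Ekeland's principle and the Cicalese–Leonardi selection principle. Theorem C uses the classical hodograph method.

## 2. Tools

Write $x=(x',x_n)$, $e=e_n$, $H=\{x_n>0\}$ and $\mathcal C_r=B'_r\times(-r,r)$, where $B_r'\subset\mathbb R^{n-1}$. By (H1),
$$\Phi(\nu)-D\Phi(\omega)\cdot\nu\ge c|\nu-\omega|^2\qquad(|\nu|=|\omega|=1). \tag{3}$$
For a set $A$ of finite perimeter with inner normal $\nu_A$, put $P_\Phi(A;U)=\int_{\partial^*A\cap U}\Phi(\nu_A)\,d\mathcal H^{n-1}$. Put also $\phi(\xi)=\Phi(-\xi,1)$ and $\mathcal Mg=\operatorname{div}D\phi(\nabla g)$.

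Besides classical uniformly elliptic theory, we use four known facts.

**(F1)** [T1] A stationary solution $v\in W^{1,p}(B_2)$ of (2) with $f=0$ is $C^1$, and $\sup_{B_{3/2}}|\nabla v|$ is bounded in terms of the data and $\|\nabla v\|_{L^p(B_2)}$. Consequently $v$ is smooth on $\{\nabla v\ne0\}$.

**(F2)** *Density and compactness.* Suppose that, for a small $\varepsilon$,
$$P_\Phi(A;U)\le(1+\varepsilon)P_\Phi(F;U)+\varepsilon|A\triangle F|$$
whenever $U\subset B_9$ is open and $A\triangle F\Subset U$. For $B_r(x)\Subset B_9$ we then have $P_\Phi(A;B_r(x))\le Cr^{n-1}$. If also $x\in\operatorname{spt}D\chi_A$, both $A$ and its complement occupy a fixed fraction of $B_r(x)$. A sequence of such sets with $\varepsilon\to0$ has a subsequence converging in $L^1_{\rm loc}$ to a local minimizer of $P_\Phi$, and the measures $P_\Phi(A;\cdot)$ converge weakly. These are the standard comparison arguments of [M, Theorems 21.11 and 21.14]; see [DM] for anisotropic perimeters.

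**(F3)** *$\varepsilon$-regularity* [B, DS, DM]. There is $b>0$, and for each small $\delta>0$ there is $\varepsilon>0$, with the following property. Suppose $S$ is a *$\Lambda$-minimizer* in $B_{2\rho}$, that is,
$$P_\Phi(S;B_{2\rho})\le P_\Phi(F;B_{2\rho})+\Lambda|S\triangle F|\quad\text{whenever }S\triangle F\Subset B_{2\rho}.$$
If $\Lambda\rho+\rho^{-n}|(S\triangle H)\cap B_{2\rho}|\le\varepsilon$, then $S=\{x_n>g(x')\}$ a.e. in $\mathcal C_\rho$, with
$$\rho^{-1}\|g\|_\infty+\|\nabla g\|_\infty+\rho^b[\nabla g]_{C^b}\le\delta. \tag{4}$$
The first variation gives $|\mathcal Mg|\le\Lambda$.

**(F4)** *Savin's theorem* [S, Theorem 1.1]. Let $F(\mathsf M,q,x)$ be continuous and nondecreasing in the matrix $\mathsf M$, with $F(0,0,x)=0$. Assume $F$ is uniformly elliptic and bounded in $C^2$ on $\{|\mathsf M|,|q|\le\delta\}\times B_\rho$. Then every viscosity solution of $F(D^2\varphi,\nabla\varphi,x)=0$ with $\|\varphi\|_{L^\infty(B_\rho)}\le c$ satisfies $\|\varphi\|_{C^2(B_{\rho/2})}\le C$. The constants $c,C>0$ depend only on $n,\rho,\delta$ and the stated bounds.

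## 3. An alternative that is uniform in σ

**Proposition 1.** There is $\eta\in(0,\frac12)$, depending only on the data, with the following property. Let $0<\sigma\le1$, and let $u\in C^1(B_{10})$ satisfy $u(0)=0$ and
$$\operatorname{div}X=0,\qquad X=Z+\sigma^2DG(\nabla u),\qquad Z\in\partial\Phi(\nabla u),$$
$$|\nabla u|^p\le1+\eta|u|/\sigma\quad\text{in }B_{10}. \tag{5}$$
Then at least one of the following holds:

* **(a)** $|\nabla u|\le1-\eta$ on $B_\eta\cap\{|u|\le\eta\sigma\}$;
* **(b)** $|\nabla u(x)-\nabla u(0)|\le|x|/(\eta\sigma)$ for $|x|\le\eta\sigma$.

Note that (5) and Gronwall's inequality along rays give
$$|\nabla u(x)|\le\exp(\eta|x|/\sigma). \tag{6}$$

**Proof.** Suppose both alternatives fail for a sequence $(u_j,\sigma_j,G_j,\eta_j)$ with fixed data and $\eta_j\to0$. We omit the index $j$. Constants are independent of $j$, and $o(1)$ refers to $j\to\infty$.

Since (a) fails, after passing to a subsequence and making one fixed rotation there are points $\bar x$ with
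$$|\bar x|\le\eta,\qquad|u(\bar x)|\le\eta\sigma,\qquad\nabla u(\bar x)\to e.$$
We may assume that $\sigma$ converges. We will show that (b) holds for large $j$.

### Step 1. An approximate calibration

Put $m(s)=(1+\eta|s|)^{1/p}$ and $k=m^{p-1}-1$, both evaluated at $s=u/\sigma$. For unit vectors $\nu$, put $h(\nu)=DG(\nu)\cdot\nu>0$.

Where $\nabla u\ne0$, let $\omega=\nabla u/|\nabla u|$. Since $|\nabla u|\le m$, convexity and (H2) give
$$DG(\nabla u)\cdot\nu\le DG(m\omega)\cdot\omega+Cm^{p-1}|\nu-\omega|\le h(\nu)+Ck+C|\nu-\omega|.$$
By (3) and Young's inequality,
$$X\cdot\nu\le\Phi(\nu)+\sigma^2h(\nu)+C\sigma^4+C\sigma^2k.$$
This also holds where $\nabla u=0$, since $Z\cdot\nu\le\Phi(\nu)$. For a large constant $C_0$, the field $Y=X/(1+C_0\sigma^2k)$ therefore satisfies
$$Y\cdot\nu\le\Phi(\nu)+\sigma^2h(\nu)+C\sigma^4,\qquad|Y|\le C,\qquad|\operatorname{div}Y|\le C\eta\sigma. \tag{7}$$
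For the last bound, use $|\operatorname{div}Y|\le C_0\sigma|k'|m|Y|$ and $|k'|m=\frac{p-1}p\eta$.

On $\mathcal D=B_9\cap\{|u|<5\sigma\}$ we have $Y\cdot\nabla u\ge c|\nabla u|$. Testing $\operatorname{div}Y$ with a cutoff times the truncation of $u$ at $\pm5\sigma$ gives
$$\int_{\mathcal D}|\nabla u|\,dx\le C\sigma. \tag{8}$$

### Step 2. Most vertical lines contain a good segment

**Claim.** There is $\Gamma\subset B_3'$ with $|B_3'\setminus\Gamma|=o(1)$ such that above each $x'\in\Gamma$ lies a vertical segment on which $u$ increases from $-3\sigma$ to $3\sigma$ and, uniformly,
$$|\nabla u-e|+|u-x_n|=o(1). \tag{9}$$

On $\mathcal D$ we have $|\nabla u|\le1+5\eta$. Hence $w=1+6\eta-\partial_nu$ satisfies
$$w\ge\eta,\qquad|\nabla u-e|^2\le2w.$$
On $\mathcal N=\mathcal D\cap\{w<\frac12\}$, the function $u$ is smooth and
$$\operatorname{div}(a\nabla w)=0,\qquad a=D^2\Phi(\nabla u)+\sigma^2D^2G(\nabla u). \tag{10}$$

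The map $y=\pi(x)=(x',u(x)/\sigma)$ is a local diffeomorphism on $\mathcal N$, though it need not be injective. The gradient and volume element in these coordinates are
$$\nabla_y\varphi=\Big(\nabla'\varphi-\frac{\nabla'u}{\partial_nu}\partial_n\varphi,\ \frac{\sigma}{\partial_nu}\partial_n\varphi\Big),\qquad d\mu=\frac{\partial_nu}\sigma\,dx.$$
By (8), $\mu(\mathcal N)\le C$. Since $D^2\Phi(z)z=0$, (H1) and (H2) give
$$c|\nabla_y\varphi|^2\le a\nabla\varphi\cdot\nabla\varphi\le C|\nabla_y\varphi|^2.$$
Also $d\mu$ is comparable to $dx/\sigma$. Thus energy estimates for (10), written in terms of $\nabla_y$ and $\mu$, are uniform in $\sigma$.

For Lipschitz $\varphi\ge0$ with compact support in $\mathcal N$, define $\pi_*\varphi(y)=\sum_{\pi(x)=y}\varphi(x)$. A partition of unity shows that $\pi_*\varphi$ is Lipschitz, that $\nabla\pi_*\varphi=\pi_*\nabla_y\varphi$, and that $\int\pi_*\varphi\,dy=\int\varphi\,d\mu$. The Euclidean Sobolev inequality gives
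$$\|\varphi\|_{L^{n/(n-1)}(\mu)}\le\|\pi_*\varphi\|_{L^{n/(n-1)}(\mathbb R^n)}\le C\int|\nabla_y\varphi|\,d\mu. \tag{11}$$

Define $\theta\to0$ by $\theta^8=2w(\bar x)$, and put
$$\ell=x_n-u,\qquad d=\max\{|x'|,\ |u|/\sigma,\ |\ell|/\theta\}.$$
The set $\{d\le4\}$ is compact in $\mathcal D$, and $d(\bar x)\to0$ because $\theta^8\ge2\eta$. Since $|\nabla_y\ell|\le C\sqrt w$, we have $|\nabla_yd|\le C$ on $\{w\le\theta^2\}$.

Let $\psi=(\theta^8-w)_+$. Test (10) with $\zeta(d)^2\psi^{2q-1}$, where $q\ge1$ and $\zeta$ is a cutoff. Applying (11) to $\zeta(d)^2\psi^{2q}$ then yields
$$\|\psi^{2q}\|_{L^{n/(n-1)}(\{d<s\},\mu)}\le\frac{Cq}{s'-s}\int_{\{d<s'\}}\psi^{2q}\,d\mu\qquad(\tfrac12\le s<s'\le1).$$
Moser iteration gives $\psi(\bar x)^2\le C\int_{\{d<1\}}\psi^2\,d\mu$. As $\psi(\bar x)=\theta^8/2$ and $\psi\le\theta^8$, we obtain
$$\mu(\{w<\theta^8,\ d<1\})\ge c. \tag{12}$$

Next test (10) with $\zeta^2(1/w-4)_+$, where $\zeta$ is a product of cutoffs in $x$ and in $u/\sigma$. Since $\mu(\mathcal N)\le C$,
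$$\int_{B_8\cap\{|u|<4\sigma,\ w<1/4\}}|\nabla_y\log w|^2\,d\mu\le C. \tag{13}$$

Let $\varphi=\chi_1(w)\chi_2(\ell/\theta)$. Here $\chi_1=1$ on $(0,\theta^8]$, $\chi_1=0$ on $[\theta^4,\infty)$, and $\chi_1$ is affine in $\log w$ in between. The cutoff $\chi_2\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$.

Over $R=B_3'\times(-3,3)$, the support of $\varphi$ is relatively compact in $\mathcal N$. By (12) and (13),
$$\int_R\pi_*\varphi\ge c,\qquad\int_R|\nabla\pi_*\varphi|\le\frac C{|\log\theta|}+C\theta.$$
Poincaré's inequality gives $|R\cap\{\pi_*\varphi=0\}|=o(1)$. So above every $x'\in B_3'$ outside a set of measure $o(1)$, there is a point with $|u|<3\sigma$, $w<\theta^4$ and $|\ell|<2\theta$.

From this point, follow the vertical line in both directions as long as $|u|<3\sigma$ and $w<\theta^2$. The resulting segment has length at most $12\sigma$, and $|\nabla u-e|+|\ell|\le C\theta$ on it. If it reaches $w=\theta^2$, then $\int|\partial_n\log w|\,dx_n\ge2|\log\theta|$ along it. Since $|\partial_n\log w|\,dx\le|\nabla_y\log w|\,d\mu$, (13) shows that this happens only for $x'$ in a set of measure at most $C/|\log\theta|$. The claim follows.

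**The goal of Steps 3–6.** Put $\phi_\sigma(\xi)=(\Phi+\sigma^2G)(-\xi,1)$. We will find a fixed $r_1\in(0,\frac12)$ and functions $\gamma$, bounded in $C^5(B'_{r_1})$, such that
$$\begin{gathered}\operatorname{div}D\phi_\sigma(\nabla\gamma)=0,\qquad|\nabla\gamma|\le1,\qquad\gamma(0)=o(\sigma),\\ u=x_n-\gamma(x')+o(\sigma)\quad\text{uniformly on }\{|x'|<r_1,\ |x_n-\gamma(x')|<\sigma/2\}.\end{gathered} \tag{14}$$
If $\lim\sigma>0$, this follows from (6) and (9), with $\gamma=0$. In Steps 3–6 we therefore assume $\sigma\to0$.

### Step 3. Level sets converge to a half-space

By the coarea formula, choose levels $t^\pm=(\pm1+o(1))\sigma$ such that $\{u>t^\pm\}$ has locally finite perimeter and $\mathcal H^{n-1}(\{u=t^\pm,\nabla u=0\})=0$. Let $t$ be either level, and put $A=\{u>t\}$.

Let $A\triangle F\Subset U\subset B_9$. Apply the divergence theorem to $\chi_A-\chi_F$ and a mollification of $Y$. The bounds (7) survive mollification. Moreover, $Y$ is continuous at $\mathcal H^{n-1}$-a.e. point of $\partial^*A$, and there $\nu_A=\nabla u/|\nabla u|$ and $k\le C\eta$. In the limit we get
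$$\begin{aligned}&P_\Phi(A;U)+\sigma^2\int_{\partial^*A\cap U}\big(DG(\nabla u)\cdot\nu_A-C\eta\big)\\&\qquad\le P_\Phi(F;U)+\sigma^2\int_{\partial^*F\cap U}\big(h(\nu_F)+C\sigma^2\big)+C\eta\sigma|A\triangle F|.\end{aligned} \tag{15}$$
Since $DG(\nabla u)\cdot\nu_A\ge0$, this implies
$$P_\Phi(A;U)\le(1+C\sigma^2)P_\Phi(F;U)+C\eta\sigma|A\triangle F|. \tag{16}$$
By (F2), along a subsequence $A$ converges to a minimizer $A_\infty$. We show that $A_\infty=H$ near $0$.

Let $\Pi=B_3'\times\{0\}$. The nonnegative measures
$$(\Phi(\nu_A)-D\Phi(-e)\cdot\nu_A)\,\mathcal H^{n-1}|_{\partial^*A}$$
converge to the corresponding measure for $A_\infty$. By Step 2, the limit dominates $(\Phi(e)+\Phi(-e))\mathcal H^{n-1}|_\Pi$. Hence a.e. point of $\Pi$ lies in $\partial^*A_\infty$. The normal there is a.e. $\pm e$, and $-e$ is excluded because the density would vanish. By (F3), $A_\infty=H$ near a.e. point of $\Pi$.

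Put $A'=A_\infty\cap\{x_n<0\}$ and $\mathcal K=\Pi\cap\operatorname{spt}\chi_{A'}$. Then $\mathcal K$ is a relatively closed proper subset of $\Pi$. Suppose it is nonempty. Choose a disk $B'_s(z_0)\Subset\Pi$ whose closure meets $\mathcal K$ in exactly one point $z$, lying on its boundary. Define the Hopf barrier
$$b_0(x')=\exp(-Ls^2)-\exp(-L|x'-z_0|^2),\qquad\Psi=x_n-\tau b_0(x'),\qquad T=D\Phi(-\nabla\Psi).$$
For $L$ large, a small ball $B$ centred at $z$, and all small $\tau>0$,
$$\operatorname{div}T=\tau\sum_{i,l<n}\Phi_{il}(-\nabla\Psi)\,\partial_{il}b_0<0\quad\text{in }B.$$

On the compact set $\partial B\cap\operatorname{spt}\chi_{A'}\cap\{b_0\le0\}$ we have $x_n<0$. Thus, for small $\tau$, $\Psi<0$ on $\partial B\cap\operatorname{spt}\chi_{A'}$, while $\Psi(z)=0$. For a.e. small $\tau'>0$, the set $V=A'\cap B\cap\{\Psi>-\tau'\}$ therefore has positive measure and is compactly contained in $B$.

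The set $A'$ has zero trace on $\Pi$, so removing $V$ from $A_\infty$ changes the perimeter only in $\{x_n<0\}$. We have $T\cdot\nu\le\Phi(\nu)$, with equality for $\nu=-\nabla\Psi/|\nabla\Psi|$. Therefore
$$P_\Phi(A_\infty;B)-P_\Phi(A_\infty\setminus V;B)\ge\int_{\partial^*V}T\cdot\nu_V=-\int_V\operatorname{div}T>0.$$
This contradicts minimality, so $\mathcal K=\emptyset$. The same argument applies to the minimizer $-(\mathbb R^n\setminus A_\infty)$. Hence $A_\infty=H$ in $B_{4r}$, for some fixed $r\in(0,\frac12)$ and for both levels.

### Step 4. Approximation by a graph to order o(σ) in measure

Let $U=B_{3r}$. By Step 3 and (F2),
$$\int_{\partial^*A\cap U}(\Phi(\nu_A)-D\Phi(e)\cdot\nu_A)\to0,\qquad\int_{\partial^*A\cap U}\nu_A\to|B_{3r}'|\,e.$$
Suppose $A\triangle F\Subset U$ and $P_\Phi(F;U)\le P_\Phi(A;U)$. The integral of the normal is the same for $F$ as for $A$. So (3) gives $\int_{\partial^*F\cap U}|\nu_F-e|^2=o(1)$, uniformly in $F$. It follows that
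$$\int_{\partial^*F\cap U}h(\nu_F)\le h(e)|B'_{3r}|+o(1).$$
On the other hand, Step 2 and nonnegativity of the integrand give
$$\int_{\partial^*A\cap U}DG(\nabla u)\cdot\nu_A\ge h(e)|B'_{3r}|-o(1).$$
The terms of order $\sigma^2$ in (15) thus cancel. There is a positive sequence $\kappa\to0$ such that
$$P_\Phi(A;U)\le P_\Phi(F;U)+\kappa^2\sigma^2+\tfrac12\kappa\sigma|A\triangle F|\quad\text{whenever }A\triangle F\Subset U.$$

Let $S$ minimize $P_\Phi(S;U)+\kappa\sigma|S\triangle A|$ among sets equal to $A$ outside $B_{2r}$. Comparison with $A$ gives
$$|S\triangle A|\le2\kappa\sigma. \tag{17}$$
The set $S$ is a $\kappa\sigma$-minimizer in $B_{2r}$ and converges to $H$ there. By (F3), $S=\{x_n>g\}$ in $\mathcal C_r$, where
$$\|g\|_{C^{1,b}(B_r')}=o(1),\qquad|\mathcal Mg|\le\kappa\sigma. \tag{18}$$

### Step 5. The approximation is uniform

We show that, for some sequence $\delta\to0$,
$$u\ge t\ \text{ on }\mathcal C_{r/2}\cap\{x_n\ge g+\delta\sigma\},\qquad u\le t\ \text{ on }\mathcal C_{r/2}\cap\{x_n\le g-\delta\sigma\}. \tag{19}$$

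Fix $z\in B'_{r/2}$. All estimates below are uniform in $z$. Put $\rho_0=\max\{(2\kappa)^{1/n},\sigma\}$ and $\rho_i=4^{-i}\rho_0$. We consider only indices with $\rho_i\ge\sigma^2$, so that $i\le C|\log\sigma|$.

Start with $g_0=g$ and $x^0=(z,g(z))$. We construct functions $g_i$ on $B'_{\rho_i}(z)$ and centres $x^{i+1}=(z,g_i(z))$ such that:

1. $|\mathcal Mg_i|\le\sigma/\rho_i$, and $g_i-x^i_n$ satisfies (4) on $B'_{\rho_i}(z)$ with right side $\frac1{100}$;
2. $|(A\triangle\{x_n>g_i\})\cap\mathcal C_{\rho_i}(x^i)|\le C_1\sigma\rho_i^n$;
3. for $i\ge1$, $\rho_i^{-1}|g_i-g_{i-1}|+|\nabla g_i-\nabla g_{i-1}|\le C_2\sigma$ on $B'_{\rho_i/2}(z)$.

For $i=0$ these follow from (17) and (18). Suppose they hold up to $i$. Then $|\nabla g_i|\le o(1)+C_2i\sigma=o(1)$ on $B'_{\rho_i/2}(z)$. Hence, uniformly in $i$,
$$|(A\triangle(x^{i+1}+H))\cap B_{\rho_i/2}(x^{i+1})|=o(1)\,\rho_i^n. \tag{20}$$

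Write $\rho=\rho_{i+1}$, and centre balls at $x^{i+1}$. Let $S'$ minimize $P_\Phi(S';B_{3\rho})+(\sigma/\rho)|S'\triangle A|$ among sets equal to $A$ outside $B_{2\rho}$. By (16) and (F2),
$$(\sigma/\rho)|S'\triangle A|\le P_\Phi(A;B_{3\rho})-P_\Phi(S';B_{3\rho})\le C\sigma^2\rho^{n-1}+C\eta\sigma|S'\triangle A|.$$
So $|S'\triangle A|\le C_1\sigma\rho^n$, with $C_1$ independent of the induction. By (20), (F3) applies to $S'$ and gives $g_{i+1}$ with properties 1 and 2.

On $B'_\rho(z)$, the difference $g_{i+1}-g_i$ has $L^1$ norm at most $CC_1\sigma\rho^n$. It solves a linear uniformly elliptic equation in divergence form, with scale-invariant $C^b$ bounds on the coefficients and right side bounded by $2\sigma/\rho$. The interior $C^1$ estimate gives property 3, with $C_2$ independent of $i$. This closes the induction.

By (20), the density estimates and the continuity of $u$,
$$\pm(u(z,x_n)-t)\ge0\quad\text{whenever}\quad\rho_i/20\le\pm(x_n-g_i(z))\le\rho_i/4.$$
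By property 3, consecutive intervals overlap, and $|g_i(z)-g(z)|\le C\sigma\rho_0$. The last radius is less than $4\sigma^2$. For the remaining points, where $|x_n-g(z)|\ge\rho_0/20$, use $|S\triangle A|\le\sigma\rho_0^n$ and the density estimates directly. This proves (19) with $\delta=C\rho_0+\sigma$.

### Step 6. Proof of (14)

Let $g^\pm$ be the graphs for the levels $t^\pm$. By (19), above each $x'\in B'_{r/2}$ there are points within $\delta\sigma$ of $g^\pm(x')$ at which $u=t^\pm$. Using (19) again, $g^+-g^-\ge-2\delta\sigma$.

If $x'\in\Gamma\cap B'_{r/2}$, then $u$ crosses $t^\pm$ strictly increasingly on the segment of Step 2. By (19), these crossings lie within $\delta\sigma$ of $g^\pm(x')$. Hence $(g^+-g^-)/\sigma\to2$ in measure on $B'_{r/2}$.

By (18), the nonnegative function $(g^+-g^-)/\sigma+2\delta$ solves a linear uniformly elliptic equation with right side $o(1)$ in $L^\infty$. The Harnack inequality and the Hölder estimate give
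$$g^+-g^-=(2+o(1))\sigma\quad\text{uniformly on }B'_{r/4}.$$

So on *every* vertical line over $B'_{r/4}$, the function $u$ rises by $(2+o(1))\sigma$ over a length $(2+o(1))\sigma$. By (5), its slope there is at most $1+o(1)$. Therefore
$$u=x_n-g^--\sigma+o(\sigma)\quad\text{for }g^--\delta\sigma\le x_n\le g^++\delta\sigma.$$
Since $t^-<u(0)=0<t^+$, (19) places the origin in this region. Thus $g^-(0)+\sigma=o(\sigma)$.

Modify $\phi_\sigma$ outside a fixed small neighbourhood of $0$ so that it is smooth and uniformly convex with bounded Hessian. Let $\gamma$ solve the modified Euler equation in $B'_{r/4}$, with boundary values $g^-+\sigma$. By (18), $g^-+\sigma-\gamma$ solves a linear uniformly elliptic equation with zero boundary values and right side $O(\kappa\sigma)+\operatorname{div}O(\sigma^2)$. Hence $\|g^-+\sigma-\gamma\|_\infty=o(\sigma)$.

In particular $\gamma\to0$ uniformly, and interior estimates give $\gamma\to0$ in $C^5(B'_{r/8})$. So $\gamma$ solves the unmodified equation there. This proves (14) with $r_1=r/8$.

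### Step 7. Conclusion

We return to general $\sigma\in(0,1]$. For $(x',y)\in B_{r_1}\subset\mathbb R^n$, define
$$\varphi(x',y)=\sigma^{-1}u(x',\gamma(x')+\sigma y)-y.$$
By (14), $\varphi\to0$ uniformly.

Identify $\xi'\in\mathbb R^{n-1}$ with $(\xi',0)$, and write $\mathsf M[\xi]=\mathsf M\xi\cdot\xi$. Put $N=(-\nabla\gamma,1)$. For $|q|<\frac12$, put
$$\hat q=\frac{q'}{1+q_n},\qquad z=(1+q_n)(N+\sigma\hat q).$$
When $q=\nabla\varphi$, we have $\nabla u=z\ne0$. So wherever $|\nabla\varphi|<\frac12$, $u$ is smooth and $(D^2\Phi+\sigma^2D^2G)(z):D^2u=0$. Divide this equation by $\sigma$. Using $D^2\Phi(z)z=0$, homogeneity, and the equation for $\gamma$, we obtain
$$\mathcal A(\nabla\varphi,x'):D^2\varphi+\mathcal B(\nabla\varphi,x')=0,$$
where
$$\mathcal A[\xi]=D^2\Phi(z)[\xi'-\xi_n\hat q]+D^2G(z)[\sigma\xi'+\xi_nN],$$
$$\mathcal B=-\Big(\frac{D^2\Phi(N+\sigma\hat q)-D^2\Phi(N)}\sigma+\sigma\big((1+q_n)D^2G(z)-D^2G(N)\big)\Big):D^2\gamma.$$

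We have $\mathcal A[\xi]\ge c|\xi'-\xi_n\hat q|^2+c\xi_n^2\ge c'|\xi|^2$ and $\mathcal B(0,x')=0$. Both $\mathcal A$ and $\mathcal B$ are bounded in $C^2$, uniformly in $\sigma$.

Multiply the operator by a nonnegative cutoff in $q$ that is supported in $\{|q|<\frac12\}$ and equals $1$ on $\{|q|\le\frac14\}$. The $C^1$ function $\varphi$ is a viscosity solution of the resulting equation in all of $B_{r_1}$. Indeed, at a contact point either the cutoff vanishes or $\varphi$ is a classical solution nearby.

By (F4), $\|\varphi\|_{C^2(B_{r_1/2})}\le C$. Since $\gamma(0)=o(\sigma)$, this gives $|D^2u|\le C/\sigma$ in $B_{c\sigma}$. Hence (b) holds for large $j$, a contradiction. ∎

## 4. The stationary estimate

**Proposition 2.** There is $\alpha_0\in(0,1)$, depending only on the data, such that every stationary solution $v$ of (2) in $B_1$ with $f=0$ and $|\nabla v|\le M$ satisfies $[\nabla v]_{C^{\alpha_0}(B_{1/2})}\le C(\text{data},M)$.

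**Proof.** First let $M=1$. Translate a given point of $B_{1/2}$ to the origin, and assume $v(0)=0$. With $\eta$ from Proposition 1, set
$$\vartheta=1-\eta,\qquad\tau=\min\Big\{\frac\eta{10},\frac{\vartheta^{(p-1)/2}}{1+\eta^{-2}}\Big\},\qquad r_k=\frac{\tau^k}{20},\qquad\mu_k=\vartheta^k,\qquad\sigma_k=\mu_k^{(p-1)/2}.$$
Consider the statement
$$|\nabla v|^p\le\mu_k^p+\eta\sigma_k|v|/r_k\quad\text{in }B_{10r_k}. \tag{$I_k$}$$
It holds for $k=0$. If $(I_k)$ holds, Proposition 1 applies to $u(x)=v(r_kx)/(r_k\mu_k)$ with $\sigma=\sigma_k$. Here $G$ is replaced by $\mu_k^{-p}G(\mu_k\,\cdot)$, which has the same data.

Alternative (a) implies $(I_{k+1})$. To see this, take a point of $B_{10r_{k+1}}\subset B_{\eta r_k}$ and put $s=|v|/(r_k\mu_k\sigma_k)$. If $s\le\eta$, then $|\nabla v|\le\mu_{k+1}$ by (a). If $s>\eta$, then
$$|\nabla v|^p\le\mu_k^p(1+\eta s)\le(1+\eta^{-2})\,\eta\sigma_k|v|/r_k\le\eta\sigma_{k+1}|v|/r_{k+1}.$$

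Put $R_k=\sigma_kr_k$, and define $\alpha_0\in(0,1)$ by $(\tau\vartheta^{(p-1)/2})^{\alpha_0}=\vartheta$. Then $\mu_k=(R_k/R_0)^{\alpha_0}$. By (6), $(I_k)$ gives $|\nabla v|\le2\mu_k$ in $B_{R_k}$.

If (a) holds at every step, it follows that $|\nabla v(x)-\nabla v(0)|\le C|x|^{\alpha_0}$. If (a) first fails at step $k$, the same bound follows for $|x|\ge\eta R_k$. For $|x|\le\eta R_k$, alternative (b) gives
$$|\nabla v(x)-\nabla v(0)|\le\frac{\mu_k|x|}{\eta R_k}\le C|x|^{\alpha_0}.$$

For $M>1$, apply this result to $v/M$, with $G$ replaced by $M^{-1}G(M\,\cdot)$. This gives an interior modulus of continuity for $\nabla v$ that depends on $M$. So on each interior ball of some radius $r(\text{data},M)$, either $|\nabla v|\le1$ or $|\nabla v|\ge\frac12$. In the first case use the result for $M=1$. In the second use uniformly elliptic theory. The exponent is thus independent of $M$. ∎

## 5. Proof of Theorem A

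In this section constants may depend on $M$, but exponents do not. Put $P=\max\{p,2\}$. If $|z_i|\le M$ and $X_i\in\partial\Phi(z_i)+DG(z_i)$, then
$$|X_i|\le C,\qquad(X_1-X_2)\cdot(z_1-z_2)\ge c|z_1-z_2|^P. \tag{21}$$

Suppose $|\nabla u|\le M$ and $\|f\|_{L^1}\le1$ on a cylinder of fixed size. A smoothly weighted spatial mean of $u$ then has time derivative bounded in $L^1$. So $u$ is continuous and $\operatorname{osc}u\le C$, and we may assume $|u|\le C$. Since $u$, $\nabla u$ and $X$ are bounded, the tests below are justified by mollification.

The first lemma gives time regularity strictly above the scaling exponent $\frac12$.

**Lemma 3.** Let $u$ solve (2) in $Q_4$, with $|\nabla u|\le M$ and $\|f\|_{L^1(Q_4)}\le\delta\le1$. Put $\gamma=\frac P{2P-1}>\frac12$. For $m>2P$ and $0<h\le1$,
$$\|u(\cdot,\cdot+h)-u\|_{L^m(Q_1)}\le C_m(h^\gamma+\delta^{1/m}).$$

**Proof.** Let $w=u(\cdot,\cdot+h)-u$. Take $\zeta\in C_c^\infty(Q_2;[0,1])$ equal to $1$ on $Q_1$. Test the equation for $w$ with $\zeta^m|w|^{m-2P}w$. By (21) and $|w|\le C$,
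$$I:=\iint\zeta^m|w|^{m-2P}|\nabla w|^P\le C\iint(\zeta|w|)^{m-2P+1}+C\delta.$$

Integrating (2) in time gives $w=h\operatorname{div}\bar X+h\bar f$, where the bars denote averages over $(t,t+h)$. Test this identity with $\zeta^m|w|^{m-2}w$:
$$J:=\iint(\zeta|w|)^m\le Ch\iint\zeta^m|w|^{m-2}|\nabla w|+Ch\iint(\zeta|w|)^{m-1}+C\delta.$$
Young's inequality gives $J\le Ch^PI+Ch^m+C\delta$. Insert the bound for $I$ and use Young's inequality again. This yields $J\le Ch^{\gamma m}+C\delta$. ∎

**Lemma 4.** Let $u$ solve (2) in $Q_2$, with $|\nabla u|\le M$ and
$$\|f\|_{L^1(Q_2)}+\int_{B_2}\int_{-4}^4\int_{-4}^4|u(x,t)-u(x,s)|\,ds\,dt\,dx\le\varepsilon\le1.$$
Then there is $v=v(x)$ with $\|\nabla v\|_{C^{\alpha_0}(B_1)}\le C$ and $\iint_{Q_1}|\nabla u-\nabla v|^P\le C\sqrt\varepsilon$.

**Proof.** Fix $0\le\theta\in C_c^\infty(-4,4)$ with $\int\theta=1$ and $\theta\ge c$ on $(-1,1)$. Put $\bar u(x)=\int\theta(t)u(x,t)\,dt$ and $w=u-\bar u$. Then $\|w\|_{L^1(Q_2)}\le C\varepsilon$ and $|w|+|\nabla w|\le C$.

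Let $v$ minimize $\int_{B_2}(\Phi+G)(\nabla v)$ in $\bar u+W_0^{1,p}(B_2)$. It is a stationary solution with $f=0$; call its flux $X_v$. Truncation and comparison with $\bar u$ give $\|v\|_\infty+\|\nabla v\|_p\le C$. Then (F1) and Proposition 2 give the stated Hölder bound.

Since $\int\theta\nabla u\,dt=\nabla\bar u$ and $\operatorname{div}X_v=0$, we have $\iint\theta X_v\cdot\nabla(u-v)=0$. Thus
$$\iint\theta(X-X_v)\cdot\nabla(u-v)=\iint\theta X\cdot\nabla(\bar u-v)+\iint\theta X\cdot\nabla w. \tag{22}$$
By (2) and $\int\theta'=0$, the first term on the right equals $\iint(\theta'w+\theta f)(\bar u-v)=O(\varepsilon)$.

For the second term, take a cutoff $\zeta\in C_c^\infty(B_2)$ with $|B_2\cap\{\zeta\ne1\}|\le C\sqrt\varepsilon$ and $|\nabla\zeta|\le C/\sqrt\varepsilon$. The contribution of $1-\zeta$ is $O(\sqrt\varepsilon)$. Testing (2) with $\theta\zeta w$ gives
$$\iint\theta\zeta X\cdot\nabla w=\iint\big(\tfrac12\theta'\zeta w^2-\theta wX\cdot\nabla\zeta+\theta\zeta fw\big)=O(\sqrt\varepsilon).$$
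The integrand on the left of (22) is nonnegative. By (21), it is at least $c|\nabla u-\nabla v|^P$ on $Q_1$. ∎

**Proof of Theorem A.** Translate a given point of $Q_1$ to the origin. The function $u_R=R^{-1}u(Rx,R^2t)$ solves (2) with the same gradient bound. For small $R$, its source has $L^1(Q_4)$ norm at most $CR^\beta$.

Fix $m>2P$ so large that $\kappa=2\gamma-1-\frac{n+2}m>0$, and put $\rho=R^{\beta/(2m\gamma)}$. Lemma 3 gives
$$\|u_R(\cdot,\cdot+h)-u_R\|_{L^m(Q_1)}\le C\rho^{2\gamma}\qquad(0<h\le8\rho^2).$$
By Hölder's inequality on $Q_{2\rho}$, and since $R^\beta\le\rho^\kappa$, the function $u_{R\rho}$ satisfies the hypothesis of Lemma 4 with $\varepsilon=C\rho^\kappa$. Hence, for $0<s<1$,
$$\frac1{|Q_s|}\iint_{Q_s}|\nabla u_{R\rho}-\nabla v(0)|\le Cs^{\alpha_0}+C\big(s^{-n-2}\rho^{\kappa/2}\big)^{1/P}.$$

Choose $s=\rho^{\kappa/(2(n+2+P\alpha_0))}$, so that the right side is at most $Cs^{\alpha_0}$. Both $s$ and $r=R\rho s$ are fixed positive powers of $R$. So for all small $r$,
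$$\inf_{\xi\in\mathbb R^n}\frac1{|Q_r|}\iint_{Q_r}|\nabla u-\xi|\le Cr^\alpha,$$
with $\alpha>0$ depending only on the data and $\beta$. This holds uniformly for all centres in $Q_1$, and likewise in a slightly larger cylinder. Campanato's characterization of parabolic Hölder spaces completes the proof. ∎

## 6. Proof of Theorem C

It suffices to take $n=2$, since extra variables can be added trivially. Put
$$a=p-1,\qquad\omega(\theta)=(\cos\theta,\sin\theta),\qquad\omega^\perp=(-\sin\theta,\cos\theta),\qquad h(s)=\int_0^1\frac{dt}{1+st^a}.$$
The function $h$ is analytic for $|s|<1$, with $h(0)=1$, $h'(0)=-1/p$ and $h+ash'=1/(1+s)$. For small $\theta$ and small $s\ge0$, define
$$x(s,\theta)=\frac\theta{1+s}\,\omega+h(s)\,\omega^\perp,\qquad U(s,\theta)=\theta s^{1/a}\Big(\frac1{1+s}-h(s)\Big).$$
Direct differentiation gives
$$x_s=-\frac\theta{(1+s)^2}\omega+h'\omega^\perp,\qquad x_\theta=ash'\omega+\frac\theta{1+s}\omega^\perp,\qquad dU=s^{1/a}\,\omega\cdot dx. \tag{23}$$
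In particular, $\det(x_s,x_\theta)=-\theta^2(1+s)^{-3}-as(h')^2<0$ unless $s=\theta=0$.

**The image.** The curve
$$c(\theta)=x(0,\theta)=(\theta\cos\theta-\sin\theta,\ \theta\sin\theta+\cos\theta)$$
bounds the open cusp $\mathcal K=\{(x_1,c_2(\tau)):\tau>0\text{ small},\ |x_1|<|c_1(\tau)|\}$, whose tip is $(0,1)$.

Since $\partial_sx_2(0,0)=-1/p$, we may use $(\theta,x_2)$ as parameters. For $x_2\le1$, the condition $s\ge0$ allows all small $\theta$. For $x_2=c_2(\tau)>1$, it means $|\theta|\ge\tau$. For fixed $x_2$, the coordinate $x_1$ is odd in $\theta$, and the sign of the determinant shows that it is strictly decreasing in $\theta$.

Thus $x(s,\theta)$ parametrizes a neighbourhood of the tip, minus $\mathcal K$, homeomorphically. The parametrization is a diffeomorphism where $s>0$.

Define $u(x(s,\theta))=U(s,\theta)$, and $u=0$ in $\mathcal K$. By (23), $\nabla u=s^{1/a}\omega$ outside $\overline{\mathcal K}$, so $u\in C^1$. The flux there is $X=(1+s)\omega$. It is divergence free because the form
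$$X^\perp\cdot dx=(1+s)h'(s)\,ds+\theta\,d\theta$$
is closed.

**The flux in the cusp.** For $x=(x_1,c_2(\tau))\in\mathcal K$, put
$$q(\theta)=x\cdot\omega(\theta)-\theta=(x-c(\theta))\cdot\omega(\theta).$$
Then $q(-\tau)<0<q(\tau)$. At any root in $(-\tau,\tau)$,
$$q'(\theta)=\frac{c_2(\tau)-c_2(\theta)}{\cos\theta}>0.$$
So there is a unique root $\theta(x)$, and it is smooth in $x$. It has the sign of $-x_1$, because $q(0)=x_1$.

Put $X=Z=\omega(\theta(x))$ in $\mathcal K$. Then $|Z|=1$, so $Z$ lies in the subdifferential of $|\cdot|$ at $0$. Since $\nabla\theta=-\omega/q'$, we have $\operatorname{div}X=\omega^\perp\cdot\nabla\theta=0$.

For $0\le\theta<\tau$,
$$(c(\tau)-c(\theta))\cdot\omega(\theta)=-\int_\theta^\tau\xi\sin(\xi-\theta)\,d\xi<0.$$
Hence $\theta(x)\to\tau$ as $x\to c(\tau)$. The symmetric statement holds on the other arc, and $\theta(x)\to0$ at the tip. So $X$ is continuous across $\partial\mathcal K$, and $\operatorname{div}X=0$ in distributions. Thus $u$ is a weak solution.

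**The exponent.** On the line $x_2=1$,
$$s=\frac p2\theta^2+O(\theta^4),\qquad x_1=-\Big(\frac13+\frac{p-1}2\Big)\theta^3+O(\theta^5).$$
Therefore $\nabla u(0,1)=0$, and $|\nabla u(x_1,1)|=s^{1/a}$ is comparable to $|x_1|^{2/(3(p-1))}$. ∎
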